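\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\SV}{SV}
\newcommand{\dd}{{\rm d}}
\newcommand{\V}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Sharp Volume Bounds for Lower Ricci Bounded Spacetimes\\
with Mean Convex Cauchy Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a future timelike complete spacetime which satisfies the strong energy condition and has a compact Cauchy surface $\Sigma^n$ of mean curvature $H>0$. Assuming that blueshifts between freely falling observers stay bounded, we prove that $\int_\Sigma (H/n)^n$ is at least the normalized spherical volume of $\Sigma$. If $\Sigma$ admits a hyperbolic metric, this is its hyperbolic volume. The result is a Lorentzian analog of the volume theorem of Besson, Courtois and Gallot (1995), and gives a singularity theorem of Hawking type in the direction of expansion. It holds in every dimension and needs no further curvature assumption. For $n\ge3$ we show that the hyperbolic bound is attained only by quotients of the Milne cone.
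\end{abstract}

\section{Introduction}

Hawking showed that a spacetime with nonnegative timelike Ricci curvature is future timelike incomplete if it has a compact Cauchy surface of negative mean curvature~\cite{Hawking}. The Riemannian counterpart is Kasue's bound on the inscribed radius of a manifold with mean convex boundary~\cite{Kasue}. Burtscher, Ketterer, McCann and Woolgar extended that bound to metric measure spaces, and identified truncated cones as its only extremals in the RCD setting~\cite{BKMW}. A synthetic version of Hawking's theorem is due to Cavalletti and Mondino~\cite{CM}. All of these results rest on a one-dimensional comparison along the geodesics normal to a hypersurface. When the hypersurface is expanding, this comparison places no limit on their length.

In this paper we show that the topology of the Cauchy surface gives an obstruction in the expanding case. A closed universe which expands forever, with bounded blueshift, must initially expand at a definite rate that is determined by its topology. The Riemannian model for this statement is a theorem of Besson, Courtois and Gallot~\cite{BCG95}, which sharpens an inequality of Gromov~\cite{Gromov}: on a closed hyperbolic $n$-manifold, no metric with $\ric\ge-(n-1)$ has less volume than the hyperbolic one.

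Inequalities of this kind are central to the program of Fischer--Moncrief~\cite{FM} and Anderson~\cite{And01}, which relates the long-time behavior of the Einstein equations to geometrization. There one uses the Hamiltonian constraint, so the problem becomes one about scalar curvature and leads to Schoen's conjecture~\cite{Schoen}. In three spatial dimensions this is settled by Perelman's work, see~\cite{And06}. Late-time limits of vacuum solutions under scale-invariant bounds on the full curvature tensor were analyzed by Anderson~\cite{And01} and Lott~\cite{Lott}. Neither approach is available here, because the strong energy condition gives no lower bound on the scalar curvature of a slice in terms of its second fundamental form. The topological singularity theorems of Gannon~\cite{Gannon} and Galloway--Ling~\cite{GL} also use covering spaces, but they proceed through trapped surfaces and do not involve volume.

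To state our results we fix some terminology. A \emph{cosmological spacetime} is a smooth, connected, globally hyperbolic spacetime $(M^{n+1},g)$, $n\ge2$, of signature $(-,+,\dots,+)$, with a compact, oriented, smooth spacelike Cauchy surface $\Sigma$, such that
\begin{gather}\label{SEC}
\ric(v,v)\ge0\qquad\text{for all timelike } v.
\end{gather}
Mean curvature always means the divergence of the future unit normal. Let $\tau$ be the Lorentzian distance, and set
\[
t(y):=\sup_{p\in\Sigma}\tau(p,y),\qquad y\in J^+(\Sigma).
\]
A unit speed geodesic from $\Sigma$ to $y$ of length $t(y)$ is called a \emph{needle}. The \emph{asymptotic volume}
\begin{gather}\label{theta}
\theta(M):=\lim_{T\to\infty}\frac{(n+1)\vol\{0<t\le T\}}{T^{n+1}}
\end{gather}
exists and does not depend on $\Sigma$ (Section~\ref{S:needles}). We use the same letters $\tau$ and $t$ on the universal cover $\tilde M$. For $x,y\in I^+(\tilde\Sigma)$ and $\epsilon>0$ we write
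\[
x\prec_\epsilon y\qquad\text{if}\qquad t(x)\ge\epsilon\,t(y)\quad\text{and}\quad\tau(x,y)\ge\epsilon\,t(y).
\]

\begin{Definition}[bounded blueshift]\label{D:blue}
Let $B_\epsilon(T)$ be the supremum of the Lorentz factors $-\la\gamma',U\ra$. Here $\gamma$ ranges over the unit speed maximizing geodesics in $\tilde M$ from $x$ to $y$ with $x\prec_\epsilon y$ and $T\le t(y)\le2T$, and $U$ ranges over the velocities of needles ending at points of $\gamma$. We say $M$ has \emph{bounded blueshift} if
\[
\liminf_{T\to\infty}B_\epsilon(T)<\infty\qquad\text{for every }\epsilon>0.
\]
\end{Definition}

Finally, let $\V(\Sigma)$ be the spherical volume of Besson, Courtois and Gallot, normalized as in Definition~\ref{D:SV}. It is a topological invariant, and
\begin{gather}\label{Vbounds}
\V(\Sigma)\ge c_n\|\Sigma\|,\qquad \V(\Sigma)\ge|\deg f|\vol(X).
\end{gather}
Here $\|\Sigma\|$ is the simplicial volume, $c_n>0$, and $f\colon\Sigma\to X$ is any continuous map to a closed oriented $n$-manifold of sectional curvature $-1$. Our main theorem is the following.

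\begin{Theorem}[volume bounds for expanding spacetimes]\label{T:main}
Let $M$ be a future timelike geodesically complete cosmological spacetime with bounded blueshift. If $\Sigma$ has mean curvature $H>0$, then
\begin{gather}\label{main}
\int_\Sigma\Big(\frac Hn\Big)^n\,\dd A\ \ge\ \theta(M)\ \ge\ \V(\Sigma).
\end{gather}
\end{Theorem}

The first inequality in \eqref{main} is the usual comparison along needles. The second is the new statement.

\begin{Corollary}[singularity theorem for expanding universes]\label{C:sing}
Let $M$ be a cosmological spacetime with $H>0$ on $\Sigma$, and let $f\colon\Sigma\to X$ be a map to a closed oriented hyperbolic $n$-manifold. If
\[
\int_\Sigma H^n\,\dd A<n^n\,|\deg f|\vol(X),
\]
then either $M$ is future timelike geodesically incomplete, or $B_\epsilon(T)\to\infty$ as $T\to\infty$ for some $\epsilon>0$.
\end{Corollary}

Without any sign condition on $H$ we also show:

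\begin{Theorem}[collapse]\label{T:collapse}
Let $M$ be a future timelike geodesically complete cosmological spacetime with bounded blueshift. If $\theta(M)=0$, then $\V(\Sigma)=\|\Sigma\|=0$.
\end{Theorem}

\begin{Remark}[on the hypotheses]\label{R:hyp}
Below, $(X,h)$ denotes a closed hyperbolic manifold.
\begin{enumerate}\itemsep=0pt
\item Inequality \eqref{main} is not a consequence of the constraint equations. The metric $-\dd r^2+\sin^2\! r\,h$ on $(0,\pi)\times X$ satisfies \eqref{SEC}. Its slices with $r<\pi/2$ have $H>0$ and $\int(H/n)^n=\cos^n\! r\,\vol(X)$. This spacetime is incomplete.

\item In contrast to Hawking's theorem, it is not enough to bound the Ricci curvature along needles. For $0<c<1$, the metric $-\dd r^2+c^2r^2h$ is future complete, has bounded blueshift, and satisfies $\ric(\partial_r,\partial_r)=0$. Its asymptotic volume is $c^n\vol(X)$.

\item The Lorentz factor in Definition~\ref{D:blue} equals $(t\circ\gamma)'$ almost everywhere. Its \emph{mean} along $\gamma$ is therefore at most $1/\epsilon$ in every spacetime. Bounded blueshift asks for a bound on its maximum, along some sequence of times. Caustics are allowed, and no decay of curvature is required. Appendix~\ref{S:criterion} gives a sufficient condition in terms of an arbitrary foliation.

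\item We do not know whether the second alternative in Corollary~\ref{C:sing} can occur in a future complete spacetime. Our proof does not remove it.

\item In Theorem~\ref{T:main}, every compact spacelike Cauchy surface of constant mean curvature $n/\lambda>0$ has volume at least $\lambda^n\theta(M)$. So the theorem bounds the reduced volume of \cite{And01,FM} from below by $\V(\Sigma)$, in all dimensions and for all matter obeying \eqref{SEC}.
\end{enumerate}
\end{Remark}

\subsection{Lorentzian cones}

The \emph{Lorentzian cone} over a Riemannian manifold $(Y^n,h)$ is $(0,\infty)\times Y$ with the metric $-\dd r^2+r^2h$. Its Ricci tensor annihilates $\partial_r$ and equals $\ric_h+(n-1)h$ on $TY$. If $Y$ is closed, its asymptotic volume is $\vol(Y,h)$. For $Y$ hyperbolic the cone is flat, and is a quotient of the Milne spacetime. These quotients show that \eqref{main} is sharp.

\begin{Theorem}[rigidity]\label{T:rigid}
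In the situation of Theorem~\ref{T:main}, let $n\ge3$ and let $f\colon\Sigma\to X$ be a map to a closed oriented hyperbolic $n$-manifold. Then
\[
\int_\Sigma(H/n)^n\,\dd A=|\deg f|\vol(X)
\]
if and only if $J^+(\Sigma)$ is isometric to a truncated cone $\big([r_0,\infty)\times\Sigma,\,-\dd r^2+r^2h\big)$, with $\Sigma$ as the slice $r=r_0$, and $f$ is homotopic to a Riemannian covering $(\Sigma,h)\to X$.
\end{Theorem}

Cones also guide the proof of Theorem~\ref{T:main}. In a cone, the distance $d$ in $Y$ between two chronologically related events is recovered from their radii and their Lorentzian distance by the law of cosines
\begin{gather}\label{cosines}
\tau^2=r_1^2+r_2^2-2r_1r_2\cosh d .
\end{gather}
In a general spacetime we use \eqref{cosines}, with $t$ in place of $r$, to \emph{define} $d$. We then map each event $y\in\tilde M$ to a unit vector of $L^2(\tilde M)$ which is supported in the past of $y$ and built from $d$. Two timelike comparison inequalities, one for $t$ and one for $\tau(\cdot,y)$, add up to the spatial Laplace comparison of hyperbolic space, up to an error. This yields the sharp bound on the energy of the map. A foliation by hypersurfaces of constant mean curvature shows that the error is small on average.

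\section{Preliminaries}

\subsection{Needles and volume comparison}\label{S:needles}

We recall some standard facts, which hold on $M$ and on $\tilde M$; see \cite{AGH,McCann,TG}. The function $t$ is continuous on $J^+(\Sigma)$ and locally Lipschitz on $I^+(\Sigma)$. The function $\tau$ is continuous, and locally Lipschitz where it is positive. The timelike cut locus of $\Sigma$, or of a point, has measure zero. Away from it, the corresponding distance function is smooth and maximizers are unique.

Suppose $t$ is differentiable along a curve at some point. By the first variation formula, its derivative there is $-\la U,\cdot\ra$, for the velocity $U$ of any needle ending at that point. The analogous statement holds for $\tau$. We will also use that future unit timelike vectors satisfy
\begin{gather}\label{boosts}
-\la v_1,v_2\ra\le2\la v_1,v_3\ra\la v_2,v_3\ra .
\end{gather}

Let $c(p)\in(0,\infty]$ be the cut time of the normal geodesic from $p\in\Sigma$. In normal coordinates,
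\[
\dd\!\vol=j(s,p)^n\,\dd s\,\dd A(p),\qquad 0<s<c(p).
\]
The Raychaudhuri equation reads
\begin{gather}\label{ray}
nj''=-\big(|K^\circ|^2+\ric(U,U)\big)j,\qquad j(0)=1,\quad j'(0)=H/n,
\end{gather}
where $K^\circ$ is the trace-free second fundamental form of the level set of $t$. Thus $j$ is concave and $j/s$ is nonincreasing. The same holds, with $j(0)=0$, in polar coordinates in the future or the past of a point.

\begin{Lemma}[comparison inequalities]\label{L:comp}
Let $s$ be one of the functions $t$, $\tau(x,\cdot)$ or $\tau(\cdot,y)$, and let $E=s\partial_s$ be its radial Euler field.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] For $0<r\le1$, the contraction $s\mapsto rs$ along maximizers is injective off the cut locus and has Jacobian at least $r^{n+1}$.
\item[$(b)$] If $\psi\ge0$ is Lipschitz with compact support in $\{s>0\}$, then
\[
\int\big(E\psi+(n+1)\psi\big)\,\dd\!\vol\ge0 .
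\]
\end{enumerate}
\end{Lemma}

\begin{proof}
The Jacobian in $(a)$ is $r\,j(rs)^n/j(s)^n\ge r^{n+1}$. For $(b)$, note that $sj'\le j$ gives $\partial_s(sj^n\psi)\le j^n(E\psi+(n+1)\psi)$. Integrate up to the cut time, where the boundary term is nonnegative.
\end{proof}

Let $V(T)=\int_{\{c>T\}}j(T,p)^n\,\dd A(p)$. Then $V(T)/T^n$ is nonincreasing, so the limit \eqref{theta} exists and
\begin{gather}\label{HK}
\theta=\lim_{T\to\infty}\frac{V(T)}{T^n}
=\int_{\{c=\infty\}}\Big(\lim_{s\to\infty}\frac js\Big)^n\dd A
\le\int_\Sigma\Big(\frac{H_+}n\Big)^n\dd A .
\end{gather}
If $\Sigma'\subset I^+(\Sigma)$ is another compact spacelike Cauchy surface, its distance function satisfies $t'\le t\le t'+\max_{\Sigma'}t$ on $J^+(\Sigma')$. Hence $\theta$ does not depend on $\Sigma$.

From now on $M$ is future timelike geodesically complete. Then $\{0\le t\le T\}$ is compact, being a closed subset of the image of $[0,T]\times\Sigma$ under the normal exponential map. Along the flow of a smooth future unit timelike vector field, $t$ increases at rate at least $1$ and is unbounded. So each level set $\Sigma_T=\{t=T\}$ is a Lipschitz graph over $\Sigma$.

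\subsection{Spherical volume}

Let $\Gamma=\pi_1(\Sigma)=\pi_1(M)$.

\begin{Definition}[spherical volume \cite{BCG91}]\label{D:SV}
Let $\Phi$ be a $\Gamma$-equivariant Lipschitz map from $\tilde\Sigma$ to the unit sphere of $L^2(\tilde\Sigma)$. It pulls the Hilbert metric back to a measurable, possibly degenerate, metric on $\Sigma$. The \emph{spherical volume} $\SV(\Sigma)$ is the infimum of the volumes of these metrics. We set
\[
\V(\Sigma):=\Big(\frac{4n}{(n-1)^2}\Big)^{n/2}\SV(\Sigma).
\]
\end{Definition}

We may replace $L^2(\tilde\Sigma)$ by $L^2(\tilde M)$, since both are countably infinite multiples of the regular representation of $\Gamma$.

\begin{Theorem}[Besson--Courtois--Gallot \cite{BCG91,BCG95}]\label{T:BCG}
Let $f\colon\Sigma\to X$ be a map to a closed oriented hyperbolic $n$-manifold. Then $\V(X)=\vol(X)$, and the inequalities \eqref{Vbounds} hold. If $n\ge3$, and $h$ is a metric on $\Sigma$ with $\ric_h\ge-(n-1)h$ and $\vol(\Sigma,h)=|\deg f|\vol(X)$, then $f$ is homotopic to a Riemannian covering.
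\end{Theorem}

\subsection{Prescribed mean curvature}

\begin{Theorem}[existence between barriers \cite{Bartnik,Gerhardt}]\label{T:pmc}
Let $S^-$ and $S^+\subset I^+(S^-)$ be compact smooth spacelike Cauchy surfaces of a globally hyperbolic spacetime. Let $h$ be a smooth function with $H_{S^-}>h$ on $S^-$ and $H_{S^+}<h$ on $S^+$. Then there is a smooth spacelike Cauchy surface $S$ between them with $H_S=h|_S$.
\end{Theorem}

We also need the following consequence of \eqref{SEC} and the second variation formula. If a geodesic of length $\ell>0$ maximizes the distance from a spacelike hypersurface $S$ to a spacelike hypersurface $S'$, then at its endpoints
\begin{gather}\label{secvar}
H_{S'}\le\frac n\ell,\qquad\text{and}\qquad H_{S'}\le\frac{nH_S}{n+\ell H_S}\quad\text{if } H_S>0.
\end{gather}

\section{Proof of the volume bounds (Theorems~\ref{T:main} and~\ref{T:collapse})}

\subsection{An equivariant map into the Hilbert sphere}

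For $x,y\in I^+(\tilde\Sigma)$ put
\[
a=\frac{t(x)}{t(y)},\qquad \ell=\frac{\tau(x,y)}{t(y)},\qquad w=\frac{1+a^2-\ell^2}{2a}.
\]
By \eqref{cosines}, $w$ plays the role of $\cosh d$. We always have $w\ge1$, because $\ell\le1-a$ whenever $\ell>0$.

Fix $R>0$. Let $\mu$ be the first Dirichlet eigenvalue of a ball of radius $R$ in hyperbolic $n$-space. It tends to $(n-1)^2/4$ as $R\to\infty$. Write the first eigenfunction as $\varphi(\cosh d)$, with $\varphi(1)=1$. On $[1,\cosh R]$ the function $\varphi$ is smooth, nonnegative and decreasing, and it solves
\begin{gather}\label{eig}
(w^2-1)\varphi''+nw\varphi'=-\mu\varphi .
\end{gather}
We set $\varphi$ and its derivatives equal to zero on $[\cosh R,\infty)$.

Let $\epsilon=1/(8\cosh R)$. Choose a smooth function $\chi\ge0$, supported in $(\epsilon,2\epsilon)$, with $\chi=1$ near $3\epsilon/2$. Define
\[
k(x,y)=\chi(a)\varphi(w),\qquad Z(y)=\int k(x,y)^2\,\dd x,\qquad
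\Phi(y)=\frac{k(\cdot,y)}{\sqrt{Z(y)}}\in L^2(\tilde M),
\]
where $\dd x$ is the spacetime volume. On the support of $k$ we have $\ell^2=1+a^2-2aw\ge1/2$. So $k$ is locally Lipschitz, and $k(\cdot,y)$ is supported in the compact set
\[
P_\epsilon(y):=\{x\colon x\prec_\epsilon y\}.
\]
Since $w=1$ along a needle to $y$, we have $Z(y)>0$. Thus $\Phi$ is locally Lipschitz and $\Gamma$-equivariant.

By bounded blueshift there are $B<\infty$ and a sequence $T\to\infty$ along which $B_{\epsilon^2/2}(T)\le B$. From now on $T$ belongs to this sequence. Let
\[
\Omega_T=\{T\le t\le2T\}\subset M,
\]
and let $\tilde\Omega_T$ be its preimage in $\tilde M$. The letter $C$ denotes constants that depend only on $n$, $R$, $\chi$ and $B$.

\begin{Lemma}[doubling]\label{L:doubling}
For all $y\in\tilde\Omega_T$ and $z\in I^+(\tilde\Sigma)$,
\begin{gather}
\vol P_{\epsilon^2/2}(y)\le C\,Z(y),\label{doub1}\\
\int_{F(z)}\frac{\dd y}{Z(y)}\le C,\qquad\text{where } F(z):=\big\{y\in\tilde\Omega_T\colon z\prec_{\epsilon/2}y\big\}.\label{doub2}
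\end{gather}
\end{Lemma}

\begin{proof}
Let $\delta>0$ be small. Move $x\in P_{\epsilon^2/2}(y)$ along the maximizer towards $y$, to the point $x'$ with $\tau(x',y)=\delta\tau(x,y)$. The blueshift bound gives $t(x')\ge(1-B\delta)t(y)$. Then move $x'$ back along its needle, to the point $x''$ with $t(x'')=a_1t(x')$, where $a_1=3\epsilon/2$. The pair $(x'',y)$ satisfies
\[
a_1(1-B\delta)\le a\le a_1,\qquad (1-a_1)(1-B\delta)\le\ell\le1-a .
\]
Since $w-1=((1-a)^2-\ell^2)/(2a)$, we can fix $\delta$, independently of $T$ and $y$, so that $k(x'',y)^2\ge1/2$. By Lemma~\ref{L:comp}$(a)$, the map $x\mapsto x''$ is injective on a set of full measure, with Jacobian at least $(\delta a_1)^{n+1}$. This proves \eqref{doub1}.

Now let $y,y'\in F(z)$, and let $\gamma$ be a unit speed maximizer from $z$ to $y'$. The function $\sigma\mapsto\tau(\gamma(\sigma),y)$ starts at a value at least $\epsilon t(y)/2$. As long as it is at least $\epsilon t(y)/4$, we have $\gamma(\sigma)\prec_{\epsilon/4}y$. Its derivative is then at least $-2B^2$, by \eqref{boosts} and the blueshift bound. Hence
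\[
\gamma(\sigma)\in P_{\epsilon/4}(y)\qquad\text{for }\sigma\le\epsilon T/(8B^2).
\]
The length of $\gamma$ is at most $2T$. So the contraction towards $z$ by the factor $\epsilon/(16B^2)$ maps $F(z)$ into $P_{\epsilon/4}(y)\subset P_{\epsilon^2/2}(y)$. Lemma~\ref{L:comp}$(a)$ and \eqref{doub1} give $\vol F(z)\le CZ(y)$ for every $y\in F(z)$, which implies \eqref{doub2}.
\end{proof}

For almost every pair $x\prec_\epsilon y$, the maximizer $\gamma$ from $x$ to $y$ and the needles to $x$ and $y$ are unique. Let $q_x$ and $q_y$ be the values of $-\la\gamma',U\ra$ at the two endpoints. Define the \emph{defect} and its average by
\begin{gather*}
D(x,y)=|\ell q_x-(w-a)|+|\ell q_y-(1-aw)|,\qquad
\bar D(y)=\frac1{Z(y)}\int_{P_\epsilon(y)}D(x,y)\,\dd x .
\end{gather*}
The defect vanishes in a cone with $t=r$. On $\tilde\Omega_T$ we have $D\le C$, and so $\bar D\le C$ by \eqref{doub1}. Let $|\dd^\perp\Phi|$ denote the Hilbert--Schmidt norm of $\dd\Phi$ restricted to $U^\perp$.

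\begin{Lemma}[energy bound]\label{L:energy}
For almost every $y\in\tilde\Omega_T$,
\[
t(y)^2\,|\dd^\perp\Phi|^2(y)\le\mu+C\bar D(y).
\]
\end{Lemma}

\begin{proof}
Let $y$ vary in the directions of $U^\perp$. Then $t(y)$ and $a$ are stationary, while $|\dd^\perp\tau|^2=q_y^2-1$. Therefore
\[
t(y)^2|\dd^\perp w|^2=\frac{\ell^2q_y^2-\ell^2}{a^2}=\frac{(1-aw)^2-\ell^2}{a^2}+O(D)=w^2-1+O(D).
\]
Normalizing $k(\cdot,y)$ removes the component of its derivative parallel to $k(\cdot,y)$. With $\alpha=\chi^2$ we obtain
\begin{gather}\label{en1}
t(y)^2|\dd^\perp\Phi|^2\le\frac1{Z(y)}\int\alpha(a)\,(w^2-1)\,\varphi'(w)^2\,\dd x+C\bar D(y).
\end{gather}

Now fix $y$ and let $x$ vary. Let $E=tU$ and $W=-\tau\gamma'(0)$ be the Euler fields of $t$ and $\tau(\cdot,y)$. They satisfy
\[
Ea=a,\qquad E\ell=-aq_x,\qquad Wa=-\ell q_x,\qquad W\ell=\ell .
\]
Using $\partial_aw=1-w/a$, $\partial_\ell w=-\ell/a$ and $\ell q_x=w-a+O(D)$, we get
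\[
Ew=O(D),\qquad Wa=a-w+O(D),\qquad Ww=\frac{w^2-1}a+O(D).
\]
The function $\eta=-\varphi\varphi'$ is nonnegative and Lipschitz. Since $w\ge1>a$ on the support of $\alpha$, the test functions
\[
\psi_1=a\,\alpha(a)\,\eta(w),\qquad\psi_2=(w-a)\,\alpha(a)\,\eta(w)
\]
are nonnegative. Up to errors $O(D)$ supported in $P_\epsilon(y)$,
\begin{align*}
W\psi_1+(n+1)\psi_1&=(a-w)(\alpha+a\alpha')\eta+\alpha(w^2-1)\eta'+(n+1)a\alpha\eta,\\
E\psi_2+(n+1)\psi_2&=-a\alpha\eta+(w-a)a\alpha'\eta+(n+1)(w-a)\alpha\eta .
\end{align*}
The terms containing $\alpha'$ cancel. By \eqref{eig}, the sum of the right-hand sides is
\[
\alpha\big((w^2-1)\eta'+nw\eta\big)=\alpha\big(\mu\varphi^2-(w^2-1)\varphi'^2\big).
\]
Both left-hand sides have nonnegative integral by Lemma~\ref{L:comp}$(b)$. Hence
\[
\int\alpha\,(w^2-1)\varphi'^2\,\dd x\le\big(\mu+C\bar D(y)\big)Z(y),
\]
and \eqref{en1} gives the claim.
\end{proof}

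The choice $\eta=-\varphi\varphi'$ is borrowed from Cheng's eigenvalue comparison~\cite{Cheng}.

\begin{proof}[Proof of Theorem~\ref{T:collapse}]
Each $\Sigma_s$ is a Lipschitz graph over $\Sigma$, so the restriction of $\Phi$ to $\tilde\Sigma_s$ is admissible in Definition~\ref{D:SV}. For almost every $s$, the tangent space of $\Sigma_s$ is $U^\perp$ almost everywhere. The arithmetic-geometric mean inequality then gives
\[
\SV(\Sigma)\le\int_{\Sigma_s}\Big(\frac{|\dd^\perp\Phi|^2}n\Big)^{n/2}\dd A .
\]
Integrate over $s\in[T,2T]$ against $\dd s/s$. The coarea formula and Lemma~\ref{L:energy} yield
\begin{gather}\label{key}
\SV(\Sigma)\log2\le\int_{\Omega_T}\Big(\frac{\mu+C\bar D}n\Big)^{n/2}\frac{\dd\!\vol}{t^{n+1}} .
\end{gather}
By \eqref{HK},
\begin{gather}\label{mass}
\int_{\Omega_T}\frac{\dd\!\vol}{t^{n+1}}=\int_T^{2T}\frac{V(s)}{s^{n+1}}\,\dd s\longrightarrow\theta\log2 .
\end{gather}
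Since $\bar D\le C$, we conclude that $\SV(\Sigma)\le C\theta$. The theorem follows from \eqref{Vbounds}.
\end{proof}

\subsection{A smooth time function}

To obtain the sharp constant we must show that $\bar D$ is small on average. This is an almost rigidity statement in the spirit of Cheeger and Colding~\cite{CC}. It requires an integral Hessian bound, which we do not have for $t$ near its cut locus. We therefore compare $t$ with mean curvature time. Level sets of a distance function were used as barriers in a similar way in~\cite{ABBZ}, and the monotonicity \eqref{mono} below is that of \cite{And01,FM}.

For the rest of this section assume $H>0$ on $\Sigma$, and fix $\lambda_0>n/\min_\Sigma H$.

\begin{Lemma}[constant mean curvature foliation]\label{L:cmc}
For each $\lambda\ge\lambda_0$ there is a unique compact spacelike Cauchy surface $S_\lambda$ of mean curvature $n/\lambda$. It lies in $\{0<t\le\lambda\}$. These surfaces form a smooth foliation of their union, and its lapse $N$ satisfies $0<N\le1$.
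\end{Lemma}

\begin{proof}
The set $\{0\le t\le\lambda\}$ is compact, so there is a smooth spacelike Cauchy surface $S^+$ in its future and disjoint from it~\cite{BS}. Choose a smooth function $h\ge n/\lambda$ which equals $n/\lambda$ on that compact set and exceeds $H_{S^+}$ on $S^+$. Theorem~\ref{T:pmc}, with $S^-=\Sigma$, gives a surface $S$ with $H_S=h$. At a maximum point of $t|_S$, \eqref{secvar} gives $n/\lambda\le H_S\le n/t$. So $t\le\lambda$ on $S$, and $H_S=n/\lambda$.

By the second inequality in \eqref{secvar}, two Cauchy surfaces of the same positive constant mean curvature cannot meet each other's chronological future. This proves uniqueness.

Let $\nu$ be the future unit normal of $S_\lambda$ and $K$ its second fundamental form. The linearized mean curvature operator $\Delta-|K|^2-\ric(\nu,\nu)$ is invertible. By the implicit function theorem and uniqueness, $S_\lambda$ depends smoothly on $\lambda$. Its normal speed solves
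\begin{gather}\label{lapse}
\Delta N=\big(|K^\circ|^2+\ric(\nu,\nu)\big)N-\frac n{\lambda^2}(1-N).
\end{gather}
The maximum principle gives $0<N\le1$.
\end{proof}

We regard $\lambda$ as a function on the foliated region, where $t\le\lambda$ and $\dd\!\vol=N\,\dd A\,\dd\lambda$. We do not claim that the foliation covers the whole future. On the foliated region define
\begin{gather*}
e=\Big(\frac1N-1\Big)+\lambda|K^\circ|+\lambda|\nabla\log N|,\qquad
b=e+(v-1)+\Big(1-\frac t\lambda\Big).
\end{gather*}
Here $\nabla$ is the gradient along $S_\lambda$, and $v(z)\ge1$ is the maximum of $-\la\nu,U\ra$ over the needles ending at $z$. All summands are nonnegative.

\begin{Lemma}[asymptotic agreement]\label{L:agree}
As $\Lambda\to\infty$,
\begin{gather}
\vol\big(\{0<t\le\Lambda\}\setminus J^-(S_\Lambda)\big)=o\big(\Lambda^{n+1}\big),\label{agree1}\\
\int_{\{\lambda_0\le\lambda\le\Lambda\}}b\,\dd\!\vol=o\big(\Lambda^{n+1}\big).\label{agree2}
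\end{gather}
\end{Lemma}

\begin{proof}
Let $A(\lambda)$ be the volume of $S_\lambda$, and let $O_\Lambda=\{\lambda_0\le\lambda\le\Lambda\}$. From $A'=(n/\lambda)\int N$ we get
\begin{gather}\label{mono}
\Big(\frac A{\lambda^n}\Big)'=-\frac n{\lambda^{n+1}}\int_{S_\lambda}(1-N)\,\dd A .
\end{gather}
So $A/\lambda^n$ decreases to a limit $\theta'$, and
\begin{gather}\label{oneN}
\int_{\lambda_0}^\Lambda\int_{S_\lambda}(1-N)\,\dd A\,\dd\lambda=o\big(\Lambda^{n+1}\big),\qquad
\vol O_\Lambda=\frac{\theta'\Lambda^{n+1}}{n+1}+o\big(\Lambda^{n+1}\big).
\end{gather}
Since $O_\Lambda\subset\{t\le\Lambda\}$, we have $\theta'\le\theta$. Applying \eqref{HK} to the Cauchy surface $S_\lambda$ gives $\theta\le A(\lambda)/\lambda^n$. Hence $\theta'=\theta$, and \eqref{agree1} follows.

We now treat the three terms of $b$. Fix $\delta>0$ and put $\Lambda_i=(1+\delta)^i$. A point with $\Lambda_{i-1}<t\le\Lambda_i$ and $\lambda>(1+\delta)t$ lies outside $J^-(S_{\Lambda_i})$. Summing \eqref{agree1} over $i$ shows that $O_\Lambda\cap\{\lambda>(1+\delta)t\}$ has volume $o(\Lambda^{n+1})$. As $\delta$ is arbitrary,
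\begin{gather}\label{tl}
\int_{O_\Lambda}\Big(1-\frac t\lambda\Big)\dd\!\vol=o\big(\Lambda^{n+1}\big).
\end{gather}

Next, $\nu(t)=v$ almost everywhere, so
\[
\frac{\dd}{\dd\lambda}\int_{S_\lambda}t\,\dd A=\int_{S_\lambda}N\Big(v+\frac{nt}\lambda\Big)\dd A .
\]
Together with \eqref{oneN} and \eqref{tl}, this gives
\[
\int_{O_\Lambda}v\,\dd\!\vol\le\Lambda A(\Lambda)-n\vol O_\Lambda+o\big(\Lambda^{n+1}\big)=\vol O_\Lambda+o\big(\Lambda^{n+1}\big),
\]
which takes care of $v-1$.

Finally, integrate \eqref{lapse} over $S_\lambda$, first against $1-N$ and then against $1$. This gives
\[
\int_{S_\lambda}|\nabla N|^2\le\int_{S_\lambda}\big(|K^\circ|^2+\ric(\nu,\nu)\big)N=\frac n{\lambda^2}\int_{S_\lambda}(1-N).
\]
We have $Ne=(1-N)+\lambda N|K^\circ|+\lambda|\nabla N|$. The Cauchy--Schwarz inequality and \eqref{oneN} therefore give $\int_{O_\Lambda}e\,\dd\!\vol=o(\Lambda^{n+1})$.
\end{proof}

\subsection{The defect is small on average}

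We lift the foliation to $\tilde M$ and assume $\epsilon T>\lambda_0$. Call $y\in\tilde\Omega_T$ \emph{covered} if it lies in $J^-(\tilde S_{2T})$. If $y$ is covered and $x\prec_\epsilon y$, then the maximizer from $x$ to $y$ stays in $\{\lambda_0\le\lambda\le2T\}$. For $r\in[0,1]$, let $z_r(x,y)$ be the point of this maximizer with $\tau(x,z_r)=r\tau(x,y)$.

\begin{Lemma}[approximate law of cosines]\label{L:cos}
For every $\delta>0$ there is a constant $C_\delta$, independent of $T$, with the following property. If $y$ is covered, $x\prec_\epsilon y$ and $D(x,y)$ is defined, then
\[
D(x,y)\le\delta+C_\delta\,\beta(x,y),\qquad\text{where }\ \beta(x,y):=b(x)+b(y)+\int_0^1b(z_r)\,\dd r .
\]
\end{Lemma}

\begin{proof}
Since $D\le C$, it suffices to show that $D\to0$ along any sequence of such pairs with $\beta\to0$. Both quantities are scale invariant, so we rescale to make $t(y)=1$. The unit speed maximizer $\gamma\colon[0,\ell]\to\tilde M$ then has $\epsilon\le\ell\le1$, and $\lambda\ge t\ge\epsilon$ along it.

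Write $\gamma'=G\nu+\xi$, where $\xi\perp\nu$ and $|\xi|^2=G^2-1$. Since $\nabla_\nu\nu=\nabla\log N$,
\begin{gather}\label{geod}
\lambda'=\frac GN,\qquad G'=-K(\xi,\xi)-G\la\nabla\log N,\xi\ra .
\end{gather}
Put $f=\lambda G$. From $\lambda K(\xi,\xi)=G^2-1+\lambda K^\circ(\xi,\xi)$ we find $|f'-1|\le G^2e$. We have no a priori bound on $G$, so we pass to $u=1/f\in(0,1/\epsilon]$. It satisfies
\[
|u'+u^2|\le e/\lambda^2\le b/\epsilon^2 .
\]
The right-hand side tends to zero in $L^1(0,\ell)$. By Gronwall's inequality,
\begin{gather}\label{gron}
u(\sigma)-\frac1{f(0)+\sigma}\longrightarrow0\qquad\text{uniformly on }[0,\ell].
\end{gather}

Let $Q=-t\la\gamma',U\ra$, where $U$ is any needle velocity at the given point of $\gamma$. Then $\epsilon\le Q\le B$, and $Q=(t^2/2)'$ almost everywhere. Moreover $Q(0)=aq_x$ and $Q(\ell)=q_y$. The rapidities of $\gamma'$ relative to $\nu$ and to $U$ differ by at most $\operatorname{arcosh}v$. Hence $|f-Q|$ is small wherever $b$ is small, uniformly along the sequence. It follows that $f-Q\to0$ at both endpoints, and in measure on $[0,\ell]$.

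In particular $f(0)$ is bounded, so \eqref{gron} gives $f(\sigma)=aq_x+\sigma+o(1)$ uniformly. By bounded convergence,
\[
\frac{1-a^2}2=\int_0^\ell Q\,\dd\sigma=a\ell q_x+\frac{\ell^2}2+o(1),\qquad q_y=aq_x+\ell+o(1).
\]
Since $\ell^2=1+a^2-2aw$, these relations say that $\ell q_x=w-a+o(1)$ and $\ell q_y=1-aw+o(1)$.
\end{proof}

It remains to average $\beta$. We adapt the proof of the segment inequality of~\cite{CC}.

\begin{Lemma}[averaged defect]\label{L:avg}
We have $\int_{\Omega_T}\bar D\,\dd\!\vol=o(T^{n+1})$.
\end{Lemma}

\begin{proof}
Set $b=0$ outside $\{\lambda_0\le\lambda\le2T\}$. Let $\mathcal F\subset\tilde M$ be a Borel fundamental domain for $\Gamma$. For a nonnegative function $\psi(x,y)$ that is invariant under the diagonal action of $\Gamma$, put
\[
[\psi]=\int_{\mathcal F\cap\tilde\Omega_T}\frac1{Z(y)}\int_{P_\epsilon(y)}\psi(x,y)\,\dd x\,\dd y .
\]
In the double integral of an invariant function, the restriction to $\mathcal F$ may be placed on either variable. We claim that
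\begin{gather}\label{segment}
[b(z_r)]\le C\int_{\mathcal F}b\,\dd\!\vol\qquad\text{for all } r\in[0,1].
\end{gather}

Suppose first that $r\le1/2$. The map $x\mapsto z_r$ is the contraction towards $y$ by the factor $1-r$, and $z_r\prec_{\epsilon/2}y$. By Lemma~\ref{L:comp}$(a)$ and \eqref{doub2},
\begin{align*}
[b(z_r)]&\le2^{n+1}\int_{\mathcal F\cap\tilde\Omega_T}\frac1{Z(y)}\int_{P_{\epsilon/2}(y)}b(z)\,\dd z\,\dd y\\
&=2^{n+1}\int_{\mathcal F}b(z)\int_{F(z)}\frac{\dd y}{Z(y)}\,\dd z\le C\int_{\mathcal F}b\,\dd\!\vol .
\end{align*}

Suppose now that $r\ge1/2$. Put $m(z)=\vol P_{\epsilon/2}(z)>0$. We have $P_{\epsilon/2}(z_r)\subset P_{\epsilon^2/2}(y)$, so \eqref{doub1} gives $1/Z(y)\le C/m(z_r)$. The map $y\mapsto z_r$ is the contraction towards $x$ by the factor $r$, and $x\prec_{\epsilon/2}z_r$. Hence
\[
[b(z_r)]\le C\int_{\mathcal F}\int_{\{z\colon x\prec_{\epsilon/2}z\}}\frac{b(z)}{m(z)}\,\dd z\,\dd x
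=C\int_{\mathcal F}b\,\dd\!\vol .
\]
This proves \eqref{segment}.

The cases $r=0$ and $r=1$ of \eqref{segment} bound $[b(x)]$ and $[b(y)]$. So $[\beta]=o(T^{n+1})$ by \eqref{agree2}. The points of $\Omega_T$ that are not covered have volume $o(T^{n+1})$ by \eqref{agree1}, and $\bar D\le C$ there. Lemma~\ref{L:cos} and \eqref{doub1} now give
\[
\int_{\Omega_T}\bar D\,\dd\!\vol\le C\delta\vol\Omega_T+C_\delta[\beta]+o\big(T^{n+1}\big).
\]
Since $\vol\Omega_T=O(T^{n+1})$ and $\delta>0$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The first inequality in \eqref{main} is \eqref{HK}. Because $\bar D$ is bounded, $(\mu+C\bar D)^{n/2}\le\mu^{n/2}+C\bar D$. Let $T\to\infty$ in \eqref{key}, and use \eqref{mass} and Lemma~\ref{L:avg}. This gives
\[
\SV(\Sigma)\le(\mu/n)^{n/2}\,\theta .
\]
The constant $B$ no longer appears. Letting $R\to\infty$, so that $\mu\to(n-1)^2/4$, we obtain $\V(\Sigma)\le\theta$.
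\end{proof}

Corollary~\ref{C:sing} follows from Theorem~\ref{T:main} and \eqref{Vbounds}.

\section{Rigidity}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
In a truncated cone, $\int_\Sigma(H/n)^n\,\dd A=\vol(\Sigma,h)$. This equals $|\deg f|\vol(X)$ if $f$ is homotopic to a Riemannian covering. We prove the converse in three steps.

1.\ By \eqref{main} and \eqref{Vbounds}, equality holds in \eqref{HK}. Since $H>0$, almost every $p\in\Sigma$ has $c(p)=\infty$ and $\lim j/s=H(p)/n$. A concave function whose initial and asymptotic slopes agree is affine. So $j=1+sH/n$ for these $p$.

The set $\{c=\infty\}$ is closed, because $t$ is continuous. Hence it is all of $\Sigma$. The normal exponential map is therefore a diffeomorphism from $[0,\infty)\times\Sigma$ onto $J^+(\Sigma)$, and $j=1+sH/n$ everywhere.

2.\ By \eqref{ray}, the level sets of $t$ are umbilic and $\ric(U,U)=0$. Thus $U$ minimizes $v\mapsto\ric(v,v)$ on the open cone of timelike vectors, which forces $\ric(U,\cdot)=0$. The contracted Codazzi equation on $\Sigma$ now reads $(1-1/n)\,\dd H=0$. So $H=n/r_0$ is constant. With $r=r_0+t$, each level set has second fundamental form $1/r$ times its metric. It follows that
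\[
g=-\dd r^2+r^2h,\qquad h=r_0^{-2}g|_\Sigma .
\]

3.\ Applying \eqref{SEC} to $\partial_r+\xi$, for short vectors $\xi\in T\Sigma$, gives $\ric_h\ge-(n-1)h$. Moreover
\[
\vol(\Sigma,h)=\int_\Sigma(H/n)^n\,\dd A=|\deg f|\vol(X).
\]
The last part of Theorem~\ref{T:BCG} completes the proof.
\end{proof}

\appendix
\section{A criterion for bounded blueshift}\label{S:criterion}

Bounded blueshift can be checked in any convenient gauge. The second alternative below involves no spatial derivatives of the metric. It therefore allows inhomogeneities of fixed size to persist for all time.

\begin{Proposition}[foliations with controlled kinematics]\label{P:criterion}
Let $M$ be a cosmological spacetime. Suppose that the causal future of some Cauchy surface is $[1,\infty)\times\Sigma$, with metric $-N^2\dd s^2+g_s$. Let $K$ be the second fundamental form of the slices. Assume that for some constant $L$,
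\[
L^{-1}\le N\le L,\qquad |K|\le L/s,
\]
and that either $|\nabla\log N|\le L/s$ everywhere or $|\partial_s\log N|\le L/s$ everywhere. Then $M$ has bounded blueshift.
\end{Proposition}

\begin{proof}
The bounds on $N$ show that $t$ and $s$ are comparable at late times. Write the velocity of a unit speed timelike geodesic as $G\nu+\xi$, where $\nu$ is the unit normal of the slices and $\xi\perp\nu$. The equations \eqref{geod} hold with $s$ in place of $\lambda$, and they give
\begin{align*}
\frac{\dd}{\dd s}\log G&=-\frac{NK(\xi,\xi)}{G^2}-\frac{N\la\nabla\log N,\xi\ra}G,\\
\frac{\dd}{\dd s}\log(NG)&=-\frac{NK(\xi,\xi)}{G^2}+\partial_s\log N .
\end{align*}
Since $|\xi|\le G$, either hypothesis implies that $G$ changes by a bounded factor while $s$ does.

Consider a geodesic of length at least $cT$ in the region $cT\le s\le T/c$, where $c>0$ is fixed. Its length is $\int(N/G)\,\dd s$, so $G\le L/c^2$ at some point. Hence $G$ is bounded along the whole geodesic, in terms of $L$ and $c$ only.

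This applies to the maximizers in Definition~\ref{D:blue}, and to the last half of any needle ending on one of them. By \eqref{boosts}, $B_\epsilon(T)$ stays bounded as $T\to\infty$.
\end{proof}

\end{document}
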